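\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Variance bounds beyond the logarithm for planar first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\footnotetext{{\em Mathematics Subject Classification.} Primary 60K35, Secondary 60E15.}

\begin{abstract}
In planar first-passage percolation, the variance of the passage time to a point at distance $n$ has been known since the 1990s to be at least of order $\log n$. We prove that it is at least of order $\exp(\frac1{12}\sqrt{\log n})$, and so exceeds every power of $\log n$. The bound holds in all directions, with no assumption on the limit shape, whenever the smallest possible weight has probability less than $1/2$. We obtain similar bounds for all absolute moments and for the lower tail. The proof combines the duality between variance and quadratic information with an induction on scales.
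\end{abstract}

\section{Introduction and main results}

\subsection{Terminology}
Attach to the nearest neighbour edges $e$ of $\Z^2$ independent weights $\omega_e$ with a common law $\mu$ on $[0,\infty)$. The \emph{time} of a path is the sum of the weights of its edges. The passage time $T(x)$ is the infimum of the times of paths from $0$ to $x$. We write $\|\cdot\|$ for the maximum norm and $Q(z,r)$ for the box $\{v\in\Z^2:\|v-z\|\le r\}$. The edges of a box are those with both endpoints in it.

Let $m$ be the smallest point of the support of $\mu$. Our only assumption is

\smallskip
{\bf (A)} \quad $\mu(\{m\})<1/2$.
\smallskip

We measure perturbations of a probability measure $P$ as Eichelsbacher and Schreiber do in \cite{ES}. A \emph{null-measure} is a signed measure of total mass $0$. The \emph{information} of a null-measure $\Theta\ll P$ is
$$ I(\Theta|P):=\frac12\int\Big(\frac{d\Theta}{dP}\Big)^2dP . $$
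The finite volume variational principle of \cite[Lemma 2]{ES} states that, for bounded $\Phi$,
\begin{equation}\label{DUAL}
 \frac12\Var_P\Phi=\sup_{\Theta}\Big(\int\Phi\,d\Theta-I(\Theta|P)\Big).
\end{equation}
It is formulated there for the Poisson process, but its proof applies to any $P$. Thus a variance is large exactly when some perturbation of bounded information has a large effect. We use this principle for indicator functions, in the following form. If $\tilde P\ll P$ is a probability measure and $D$ is an event, then by the Cauchy--Schwarz inequality
\begin{equation}\label{CS}
 \tilde P(D)^2\le\big(1+2I(\tilde P-P|P)\big)\,P(D).
\end{equation}

\subsection{Lower bounds for the variance and other moments}
Our first main result is the following.

\begin{theorem}\label{MAIN}
Assume {\bf (A)} and let $q>0$. There is $c=c(\mu,q)>0$ such that, for all $x\in\Z^2$ with $n=\|x\|$ large enough,
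$$ \inf_{a\in\mathbb R}\EE|T(x)-a|^q\ \ge\ c\exp\Big(\frac{q^2}{8(q+4)}\sqrt{\log n}\Big). $$
In particular,
$$ \Var T(x)\ \ge\ c\exp\Big(\frac1{12}\sqrt{\log n}\Big). $$
\end{theorem}

Infinite values of the left-hand sides are allowed.

Let us compare this with earlier work. Pemantle and Peres \cite{PP}, for exponential weights, and Newman and Piza \cite{NP}, for general weights, showed that $\Var T(x)\ge c\log n$. The argument of \cite{NP} is related to that of Wehr and Aizenman \cite{WA}. Chatterjee \cite{Ch}, Damron, Hanson, Houdr\'e and Xu \cite{DHHX}, and Bates and Chatterjee \cite{BC} showed that fluctuations of size $\sqrt{\log n}$ occur with probability bounded away from zero. Newman and Piza also obtained a bound of power type in directions in which the limit shape is curved in a suitable sense. Such directions exist, but their argument does not identify one. Whether the logarithm can be improved without such information is a long-standing question, and we refer to \cite{ADH} for a survey. To our knowledge, Theorem \ref{MAIN} is the first bound of larger order than $\log n$ that holds in every direction.

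The conjectured order of the variance is $n^{2/3}$, and for general weights with suitable moments the upper bound $Cn/\log n$ is known \cite{BKS,DHS}. We do not reach a positive power of $n$. Moreover, Theorem \ref{MAIN} concerns moments, and does not assert that deviations of this size have probability bounded away from zero.

The logarithmic bound has a simple reading in terms of \eqref{DUAL}. Lowering each weight in a box of radius $r$ by about $1/r$ costs bounded information and saves a bounded amount of time. Every dyadic scale therefore contributes a constant to the variance. We go further by means of a dichotomy.

Suppose first that the geodesic prefers vertices whose passage time from one of its endpoints lies in a lower tail of probability $1/R$. These vertices are sparse, and they can be recognized while the environment is being explored. A null-measure concentrated on them saves time $\sqrt R$ at bounded cost.

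In the opposite case, there are many deterministic vertices through which a path can be routed with no loss of time, at a cost polynomial in $R$ in probability. Each such vertex gives a new chance to realize a rare saving that is already known at a smaller scale. One of these trials succeeds, so the rarity of that saving is not inherited by the larger scale. This allows the saving to be doubled each time the scale is multiplied by a fixed power of $R$.

Some ingredients have precedents. The growth process serves as a filtration in \cite{PP}, and a weight is lowered by taking a minimum with an independent variable in \cite{BC}. The second case is reminiscent of the heuristic picture in \cite{BDMM} of fronts driven by rare advanced particles.

\subsection{Lower tail estimates}
The induction gives a statement on all quantiles that are not too extreme. This is our second main result.

\begin{theorem}\label{TAIL}
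Assume {\bf (A)} and let $n=\|x\|$ be large enough. Then, for every $t$ with $\PP(T(x)\le t)\ge n^{-1/9}$,
$$ \PP\Big(T(x)\le t-\tfrac13e^{\frac18\sqrt{\log n}}\Big)\ \ge\ e^{-\sqrt{\log n}}\ \PP(T(x)\le t)^2 . $$
\end{theorem}

\section{Examples}

\subsection{Richardson's growth model}
For exponential weights, $T(x)$ is the time at which $x$ is infected in Richardson's model, the continuous time version of the Eden model. This is the setting of \cite{PP}. By Theorem \ref{MAIN}, the variance of the infection time grows faster than any power of $\log\|x\|$, along the axes as in every other direction.

\subsection{Weights without atoms}
Condition {\bf (A)} holds for every law without atoms. Neither a density nor a moment condition is needed. For very heavy tails the variance may be infinite, and the case of small $q$ in Theorem \ref{MAIN} is then the relevant one.

\subsection{Weights with two values}
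For $\mu=p\delta_0+(1-p)\delta_1$ our results apply when $0<p<1/2$. At $p=1/2$ the fluctuations are only of order $\sqrt{\log n}$, see \cite{KZ}. For $\mu=p\delta_1+(1-p)\delta_2$ our results again apply when $0<p<1/2$. In this case the logarithmic bound of \cite{NP} extends to all $p$ below the critical probability of oriented percolation, and we do not treat that additional range.

\section{Proof of Theorem \ref{MAIN}}\label{SEC3}
By {\bf (A)} we can fix $\delta>0$ and $w>m+2\delta$ such that
$$ \mu([m+2\delta,w])>1/2 . $$
Call an edge \emph{active} if its weight is at most $w$, and \emph{heavy} if its weight lies in $[m+2\delta,w]$. Let $\nu$ be the law $\mu$ conditioned on $[0,w]$, and put $\kappa:=\nu([m,m+\delta])>0$.

Constants below depend only on $\mu$, and on $q$ where it appears. We always take $n=\|x\|$ large in terms of these, and we put
$$ R:=\exp\big(\tfrac14\sqrt{\log n}\big),\qquad Q:=Q(x,n-1). $$
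Note that $0\notin Q$.

The \emph{pattern} consists of the set of inactive edges of $Q$ and their weights. Given the pattern, the weights of the active edges of $Q$ are independent with law $\nu$. We call the pattern \emph{regular} if the following holds for every box $Q(z,r)\subseteq Q$ with integer $r\ge(\log n)^2$.

\smallskip
{\bf (R1)} Given the pattern, with probability at least $1-r^{-2}$, every self-avoiding path in $Q(z,r)$ with at least $r/4$ edges contains at least $c_1r$ heavy edges.

\smallskip
{\bf (R2)} If $Q(z,2r)\subseteq Q$, then $Q(z,2r)$ contains a circuit of at most $C_1r$ active edges which has $Q(z,r)$ in its interior.
\smallskip

By Lemma \ref{REG} below, $c_1,C_1>0$ can be chosen so that the pattern is regular with probability at least $1-1/n$.

Fix a regular pattern, and let $r$ be a power of $2$. A \emph{local problem of radius $r$} consists of
\begin{itemize}
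\item a target $y$ with $Q(y,r)\subseteq Q$,
\item a finite subgraph $G$ of $\Z^2$ containing the origin and all edges of $Q(y,r)$,
\item arbitrary fixed weights in $[0,\infty)$ on the remaining edges of $G$.
\end{itemize}
The inactive edges of $Q(y,r)$ have the weights given by the pattern. The active ones, called the \emph{random edges} of the problem, have independent weights with law $\nu$. We write $P$ and $E$ for this product measure and its expectation. We write $T\in[0,\infty]$ for the passage time from $0$ to $y$ in $G$.

The induction concerns the following property, for $\rho,s>0$.

\smallskip
{\bf H}$(\rho,s)$: \ For every local problem, of any radius $r$, and every $t$ with $P(T\le t)\ge\rho/r$, we have
$$ P(T\le t-s)\ge R^{-3}\,P(T\le t)^2 . $$

The next proposition is proved in Section \ref{LOCAL}.

\begin{proposition}\label{KEY}
There is $c_2>0$ such that the following holds for all large $n$ and all regular patterns.
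\begin{itemize}
\item[(a)] Property {\bf H}$(n^{7/8},\frac12\sqrt R)$ holds.
\item[(b)] Let $16\delta^2\le S\le R$ and $S\ge 1$. If a local problem has radius at least $n^{7/8}$ and $P(T\le t)\ge1/2$, then
$$ P(T\le t-\sqrt S)\ge \frac{c_2}4\qquad\text{or}\qquad P(T\le t-\sqrt R)\ge\frac{\kappa}{8S^2}. $$
\end{itemize}
\end{proposition}

Let $r$ be the largest power of $2$ not exceeding $n-1$, so that $r\ge n/4$. For $\ell\ge2n$ let $T_\ell$ be the passage time from $0$ to $x$ inside $Q(0,\ell)$. Then $T_\ell\downarrow T(x)$ as $\ell\to\infty$. Let $\mathcal F$ be generated by the pattern and by the weights of all edges other than those of $Q(x,r)$. Given $\mathcal F$, if the pattern is regular, $T_\ell$ is the passage time of a local problem of radius $r$.

Let $T'_\ell$ and $T'(x)$ be the corresponding times after the active edges of $Q(x,r)$ have been resampled from $\nu$. Given $\mathcal F$, the variables $T_\ell$ and $T_\ell'$ are independent and have the same law. Apply Proposition \ref{KEY}(b) with $t$ a median of this law and with $S:=R^{q/(q+4)}$. Since $T'_\ell\ge t$ with conditional probability at least $1/2$, on regular patterns we get
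$$ \EE\big[\min(|T_\ell-T'_\ell|,\sqrt R)^q\,\big|\,\mathcal F\big]\ \ge\ \frac12\min\Big(\frac{c_2}4S^{q/2},\ \frac\kappa8R^{q/2}S^{-2}\Big). $$
Our choice of $S$ gives $S^{q/2}=R^{q/2}S^{-2}=R^{q^2/(2q+8)}$. Take expectations and let $\ell\to\infty$. By bounded convergence,
$$ \EE|T(x)-T'(x)|^q\ge c\,R^{q^2/(2q+8)} . $$
As $T'(x)$ has the law of $T(x)$, the left-hand side is at most $2^{q+1}\EE|T(x)-a|^q$ for every $a$. This proves the theorem. \qed

\section{Proof of Theorem \ref{TAIL}}
We keep the notation of Section \ref{SEC3} and put $p:=\PP(T(x)\le t)\ge n^{-1/9}$. Choose $\ell$ so large that $\PP(T_\ell\le t+1)\ge p/2$. Let $X:=\PP(T_\ell\le t+1\,|\,\mathcal F)$. Let $X'$ equal $X$ if the pattern is regular and $X\ge4n^{-1/8}$, and let it equal $0$ otherwise. Then
$$ \EE X'\ge p/2-1/n-4n^{-1/8}\ge p/4 . $$
Since $n^{7/8}/r\le4n^{-1/8}$, Proposition \ref{KEY}(a) applies whenever $X'>0$. Using also $T(x)\le T_\ell$, we obtain
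$$ \PP\big(T(x)\le t+1-\tfrac12\sqrt R\big)\ge R^{-3}\,\EE (X')^2\ge\tfrac1{16}R^{-3}p^2\ge R^{-4}p^2 . $$
It remains to note that $\frac12\sqrt R-1\ge\frac13\sqrt R$ and $R^4=e^{\sqrt{\log n}}$. \qed

\section{Properties of local problems}\label{LOCAL}
In this section we show that regular patterns are typical, and we prove Proposition \ref{KEY}. From Subsection \ref{PERT} on, a regular pattern is fixed. All constants are uniform in the pattern and in the local problem.

\subsection{Regular patterns}
We use the following estimate of Kesten \cite[Proposition 5.8]{Ke}. Suppose that i.i.d.\ nonnegative weights on $\Z^2$ vanish with probability less than $1/2$. Then there are $\alpha,c,C>0$ such that, for all $j\ge1$,
\begin{equation}\label{KESTEN}
 \PP\left(\begin{array}{c}\text{some self-avoiding path from $0$ has}\\ \text{at least $j$ edges and time less than $\alpha j$}\end{array}\right)\le Ce^{-cj}.
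\end{equation}

\begin{lemma}\label{REG}
For suitable $c_1,C_1>0$ and all large $n$, the pattern is regular with probability at least $1-1/n$.
\end{lemma}

\begin{proof}
Apply \eqref{KESTEN} to the indicators of heavy edges, and sum over the starting points in $Q(z,r)$. For suitable $c_1$, the event described in {\bf (R1)} fails with unconditional probability at most $Cr^2e^{-cr}$. By Markov's inequality, the pattern violates {\bf (R1)} for this box with probability at most $Cr^4e^{-cr}$.

For {\bf (R2)}, apply \eqref{KESTEN} on the dual lattice. Give a dual edge weight $1$ if it crosses an active edge, and weight $0$ otherwise. Let $F$ be the set of faces having a vertex in $Q(z,r)$. Outside an event of probability $Cr^2e^{-cr}$, every dual path from $F$ to a face not contained in $Q(z,2r)$ crosses at least $\alpha r$ active edges.

In that case, for integers $0\le j<\alpha r$, let $F_j$ be the set of faces that can be reached from $F$ by crossing at most $j$ active edges. It is connected and lies in $Q(z,2r)$. Its outer boundary is therefore a circuit in $Q(z,2r)$ with $Q(z,r)$ in its interior. Each edge of this circuit is active, and both faces adjacent to it belong to $F_{j+1}$. Hence these circuits are edge-disjoint. Since $Q(z,2r)$ has at most $50r^2$ edges, one of them has at most $50r/\alpha$ edges.

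There are at most $Cn^3$ boxes, each with $r\ge(\log n)^2$, so a union bound completes the proof.
\end{proof}

\subsection{Information of adapted perturbations}\label{PERT}
An \emph{exploration} of a local problem reveals the weights of the random edges one at a time, and \emph{marks} some of these edges. The choice of the next edge, and the decision whether to mark it, may depend only on the weights revealed before.

\begin{lemma}\label{TILT}
Consider an exploration which marks at most $N$ edges, and let $h\ge1$ be an integer. Let $D$ be an event on which some self-avoiding path from $0$ to $y$ has time at most $t$ and contains at least $h$ marked heavy edges. If $4\delta\le s\le\delta h/4$, then
$$ P(T\le t-s)\ge\frac14\exp\Big(-\frac{4Ns^2}{\kappa^2\delta^2h^2}\Big)P(D)^2 . $$
\end{lemma}

\begin{proof}
Put $\eps:=2s/(\delta h)\le1/2$. Run the exploration on $\omega$, and define new weights $\omega'$ as follows. Each marked edge is \emph{selected} independently with probability $\eps$. For a selected edge put $\omega'_e:=\min(\omega_e,\zeta_e)$, where the $\zeta_e$ are independent with the law $\nu$ conditioned on $[m,m+\delta]$. For all other edges put $\omega'_e:=\omega_e$. Let $\tilde P$ be the law of $\omega'$.

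Given $\omega\in D$, fix a path as in the statement and $h$ marked heavy edges on it. The number of selected edges among these is binomial with mean $2s/\delta$. By Chebyshev's inequality, it is at least $s/\delta$ with probability at least $1-2\delta/s\ge1/2$. Each such edge is lowered by at least $\delta$, and no weight is increased. Hence
\begin{equation}\label{EFFECT}
 \tilde P(T\le t-s)\ge P(D)/2 .
\end{equation}

We next bound the information of $\tilde P-P$. The law of $\min(\omega_e,\zeta_e)$ is at most $(1+1/\kappa)\nu$. It can thus be written as $(1+g)\nu$, with $\int g\,d\nu=0$ and $-1\le g\le1/\kappa$. Let $e_1,e_2,\dots$ be the random edges in the order of the exploration, and let $\chi_j\in\{0,1\}$ indicate whether $e_j$ is marked. Given the pairs $(\omega_{e_i},\omega'_{e_i})$ for $i<j$, both $e_j$ and $\chi_j$ are determined, and $\omega'_{e_j}$ has law $(1+\eps\chi_jg)\nu$.

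Let $\mathbf P$ be the joint law of $(\omega,\omega')$, and put
$$ Z:=\prod_j\big(1+\eps\chi_jg(\omega'_{e_j})\big)>0,\qquad d\mathbf P^*:=Z^{-1}d\mathbf P . $$
Then $\mathbf P^*$ is a probability measure under which each $\omega'_{e_j}$ has conditional law $\nu$ given the earlier pairs. So $\omega'$ has law $P$ under $\mathbf P^*$, and $d\tilde P/dP=\mathbf E^*[Z\,|\,\omega']$. The square of the $j$-th factor of $Z$ has conditional $\mathbf P^*$-mean at most $(1+\eps^2/\kappa^2)^{\chi_j}$, and $\sum_j\chi_j\le N$. Therefore
$$ 1+2I(\tilde P-P|P)\le\mathbf E^*Z^2\le\exp(N\eps^2/\kappa^2). $$
Together with \eqref{CS} and \eqref{EFFECT}, this gives the assertion.
\end{proof}

\subsection{The dichotomy}
Consider a local problem of radius $r$ and a threshold $t$, and put $p:=P(T\le t)$. The edges of $Q(y,r/2)$ are called \emph{inner}, and the other edges of $G$ \emph{outer}. Let $G^-$ be the graph $G$ with the inner edges removed. Define
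\begin{align*}
 A(v)&:=\text{passage time from $0$ to $v$ in }G^-,\\
 B(v)&:=\text{passage time from $v$ to $y$ in }G,\\
 \mathcal O&:=\{v:\ 5r/8\le\|v-y\|\le7r/8\},\\
 M&:=P(T\le t\,|\,\text{weights of the outer edges}).
\end{align*}
We call the threshold $t$ \emph{balanced} if
$$ P(T\le t,\ M\le2p)\ge p/2 . $$
This is automatic when $p\ge1/2$.

For $S\ge1$, an \emph{$S$-pin} is a deterministic pair $(v,a)\in\mathcal O\times\mathbb R$ such that
$$ P(A(v)\le a)\ge\frac1S\qquad\text{and}\qquad P(B(v)\le t-a)\ge\frac{\kappa p}S . $$

\begin{lemma}\label{DICH}
There is $c_2>0$ with the following property. Let $r\ge R$, $p\ge1/r$ and $\max(1,16\delta^2)\le S\le R$, and let $t$ be balanced. Then at least one of the following holds.
\begin{itemize}
\item[(i)] $P(T\le t-\sqrt S)\ge c_2p^2$.
\item[(ii)] There is a sequence of at least $c_1r/3$ $S$-pins $(v_j,a_j)$ with $a_{j+1}\ge a_j+2\delta$ for all $j$.
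\end{itemize}
\end{lemma}

\begin{proof}
Let $F_v$ and $F'_v$ be the distribution functions of $A(v)$ and $B(v)$, with value $1$ at $\infty$. Consider the random sets
$$ \Lambda:=\{v\in\mathcal O:F_v(A(v))\le1/S\},\qquad
   \Lambda':=\{v\in\mathcal O:F'_v(B(v))\le p/S\}. $$
Since $|\mathcal O|\le4r^2$, we have $E|\Lambda|\le4r^2/S$ and $E|\Lambda'|\le4pr^2/S$. The set $\Lambda$ depends on outer edges only, so
$$ E\big[|\Lambda|;\,T\le t,\,M\le2p\big]=E\big[|\Lambda|M;\,M\le2p\big]\le8pr^2/S . $$
With $L:=128r^2/S$, Markov's inequality gives
$$ P(|\Lambda|>L,\,T\le t,\,M\le2p)\le\frac p{16},\qquad P(|\Lambda'|>L)\le\frac p{32}. $$

On $\{T\le t\}$ choose, by a fixed rule, a self-avoiding geodesic $\gamma$ from $0$ to $y$. Before it first meets $Q(y,r/2)$, it has a segment $\gamma'$ which lies in $\mathcal O$ and has at least $r/4$ edges. For each vertex $v$ of $\gamma'$, the time of $\gamma$ up to $v$ equals $A(v)$, and the remaining time equals $B(v)$.

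Let $D_0$ be the event that $T\le t$, that $|\Lambda|,|\Lambda'|\le L$, and that $\gamma'$ has at least $c_1r$ heavy edges. By balance, {\bf (R1)} and $r^{-2}\le p/16$,
$$ P(D_0)\ge\frac p2-\frac p{16}-\frac p{32}-\frac p{16}\ge\frac p4 . $$
Write the heavy edges of $\gamma'$ as $uv$, with $u$ visited before $v$. Let $D_1\subseteq D_0$ be the event that at least $c_1r/3$ of them have $u\in\Lambda$. Let $D_2\subseteq D_0$ be the event that at least $c_1r/3$ of them have $v\in\Lambda'$.

Suppose that $P(D_1)\ge p/8$. Run Dijkstra's algorithm from $0$ in $G^-$. It treats the vertices $u$ in increasing order of $A(u)$, and when it treats $u$ it reveals the unrevealed random edges of $G^-$ at $u$. At that moment $A(u)$ is known, and so it is known whether $u\in\Lambda$. Mark the edges revealed at $u$ if $u$ is among the first $\lfloor L\rfloor$ vertices of $\Lambda$ to be treated. Reveal the remaining random edges at the end, without marks.

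A heavy edge $uv$ of $\gamma'$ has $A(u)<A(v)$, so it is revealed at $u$. On $D_1$, therefore, $\gamma$ contains at least $h:=\lceil c_1r/3\rceil$ marked heavy edges. Apply Lemma \ref{TILT} with $N=4L$ and $s=\sqrt S$, which is admissible for large $n$. Since
$$ Ns^2/h^2\le 4608/c_1^2, $$
we obtain (i). If $P(D_2)\ge p/8$, the same argument applies to Dijkstra's algorithm started from $y$ in $G$, with $B$ and $\Lambda'$ in place of $A$ and $\Lambda$.

Otherwise $D_0\setminus(D_1\cup D_2)$ is not empty, and we fix a configuration in it. In this configuration $\gamma'$ has at least $c_1r/3$ heavy edges $v_jv_j'$, listed in their order along $\gamma$, with $v_j\notin\Lambda$ and $v'_j\notin\Lambda'$. Let $a_j$ be the value of $A(v_j)$ in this configuration. Then $a_{j+1}\ge a_j+2\delta$ and $P(A(v_j)\le a_j)>1/S$.

The value of $B(v'_j)$ in this configuration is at most $t-a_j-m-\delta$. Hence the event $\{B(v'_j)\le t-a_j-m-\delta\}$ has probability greater than $p/S$. The edge $v_jv'_j$ is a random edge, and its weight is at most $m+\delta$ with probability $\kappa$. Both events are decreasing, so by Harris' inequality \cite{Ha} they occur together with probability at least $\kappa p/S$. In that case $B(v_j)\le t-a_j$. This proves (ii).
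\end{proof}

\subsection{Repeated trials}
The point of the next lemma is that the factor $R^{-3}$ in {\bf H}$(\rho,s)$ does not appear in its conclusion.

\begin{lemma}\label{TRIALS}
Suppose that {\bf H}$(\rho,s)$ holds, where $\rho\ge R$ and $s\le\sqrt R$. Consider a local problem of radius $r\ge R^{19}\rho$ and a threshold $t$ for which alternative {\rm (ii)} of Lemma \ref{DICH} holds with some $S\le R$. Then
$$ P(T\le t-2s+w)\ge\frac{\kappa p}{4S^2}. $$
\end{lemma}

\begin{proof}
Let $r'$ be the power of $2$ in $[4R^5\rho,8R^5\rho)$, and put
$$ \eta:=\tfrac1{16}R^{-13},\qquad K:=\lceil1/\eta\rceil,\qquad\Delta:=C_1wr'+2s . $$
Write $T^*$ for the passage time in any local problem of radius $r'$, and suppose that $P(T^*\le a)\ge1/(2R)$. By {\bf H}$(\rho,s)$ we get $P(T^*\le a-s)\ge\frac14R^{-5}\ge\rho/r'$, so that property can be applied once more. Thus
\begin{equation}\label{TWICE}
 P(T^*\le a)\ge\frac1{2R}\quad\Longrightarrow\quad P(T^*\le a-2s)\ge\eta .
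\end{equation}

We have $K\lceil\Delta/(2\delta)\rceil\le CR^{18}\rho\le c_1r/3$. By passing to a subsequence of the pins, we obtain $S$-pins $(v_i,a_i)$, $1\le i\le K$, with $a_i\ge a_{i-1}+\Delta$. Here we set $a_0:=a_1-\Delta$. Since $2r'<r/8$, each box $Q(v_i,2r')$ lies in $Q(y,r)$ and is disjoint from $Q(y,r/2)$.

Let $\mathcal W_a:=\{v:A(v)\le a\}$. Let $\mathcal G_a$ be the $\sigma$-field generated by $\mathcal W_a$ and by the weights of the edges of $G^-$ with an endpoint in $\mathcal W_a$. We call these edges \emph{revealed} at time $a$. The $\sigma$-fields $\mathcal G_a$ increase with $a$. For each set $U$, the event $\{\mathcal W_a=U\}$ depends only on the edges of $G^-$ with an endpoint in $U$. Hence, given $\mathcal G_a$, the unrevealed random edges are still independent with law $\nu$.

Say that trial $i$ \emph{succeeds}, and call this event $E_i$, if every path in $G$ from $v_i$ to $y$ meets $\mathcal W_{a_i-2s}$. Then $E_i\in\mathcal G_{a_i-2s}$, and $E_i$ occurs whenever $A(v_i)\le a_i-2s$. Let $D_i\in\mathcal G_{a_{i-1}}$ be the event that no earlier trial succeeds, and put $\pi:=P(\bigcup_iE_i)$.

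\smallskip
\emph{Step 1: $\pi\ge1/(4S)$.}
Let $\mathcal H_i$ be generated by the weights of all edges other than those of $Q(v_i,r')$. Given $\mathcal H_i$, the variable $A(v_i)$ is the passage time of a local problem of radius $r'$, with graph $G^-$ and target $v_i$. Put
$$ V_i:=\big\{P(A(v_i)\le a_i\,|\,\mathcal H_i)\ge1/(2S)\big\}. $$
Since $P(A(v_i)\le a_i)\ge1/S$, we have $P(V_i)\ge1/(2S)$. By \eqref{TWICE}, $P(E_i|\mathcal H_i)\ge\eta$ on $V_i$.

Let $U_i$ be the event that $\mathcal W_{a_{i-1}}$ does not meet $Q(v_i,r')$. This event does not depend on the edges of $Q(v_i,r')$, and on it none of them is revealed at time $a_{i-1}$. So $D_i\cap U_i\in\mathcal H_i$, and
\begin{equation}\label{FRESH}
 P(E_i\cap D_i\cap U_i)\ge\eta\,P(D_i\cap U_i\cap V_i).
\end{equation}

If $U_i$ fails, consider the circuit around $Q(v_i,r')$ given by {\bf (R2)}. It lies in $G^-$ and separates $Q(v_i,r')$ from both $0$ and $y$, so it meets $\mathcal W_{a_{i-1}}$. Its time is at most $C_1wr'$, so all of it lies in $\mathcal W_{a_i-2s}$. Thus $U_i^c\subseteq E_i$. Combining this with \eqref{FRESH} gives
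$$ P(E_i\cap D_i)\ge\eta\,P(D_i\cap V_i)\ge\eta\Big(\frac1{2S}-\pi\Big). $$
Summing over $i$ yields $\pi\ge K\eta\,(1/(2S)-\pi)$. As $K\eta\ge1$, it follows that $\pi\ge1/(4S)$.

\smallskip
\emph{Step 2: completing the path.}
The events $E_i\cap D_i\in\mathcal G_{a_i-2s}$ are disjoint, and their union has probability $\pi$. Condition on $\mathcal G_{a_i-2s}$, on the event $E_i\cap D_i$. Form $\omega^*$ from $\omega$ by resampling, independently from $\nu$, the random edges revealed at time $a_i-2s$. The conditional law of $\omega^*$ is $P$. Since $(v_i,a_i)$ is an $S$-pin, with conditional probability at least $\kappa p/S$ there is a path from $v_i$ to $y$ whose $\omega^*$-time is at most $t-a_i$.

By $E_i$, this path has a last vertex $z$ in $\mathcal W_{a_i-2s}$. After $z$ it uses at most one revealed edge, namely the first. On that edge $\omega$ exceeds $\omega^*$ by at most $w$, because random edges have weight at most $w$ and the other edges are not resampled. Therefore, in the configuration $\omega$,
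$$ T\le A(z)+w+(t-a_i)\le t-2s+w . $$
Summing over $i$ gives $P(T\le t-2s+w)\ge\pi\kappa p/S$, and Step 1 completes the proof.
\end{proof}

\subsection{Induction on scales}
Put
$$ s_k:=(2^k+1)w,\qquad\rho_k:=R^{19k+1},\qquad k\ge0, $$
so that $s_{k+1}=2s_k-w$.

\begin{lemma}\label{IND}
For all large $n$, property {\bf H}$(\rho_k,s_k)$ holds for every $k$ with $s_k\le\sqrt R$.
\end{lemma}

\begin{proof}
Let $k=0$, and consider a local problem of radius $r$ with $p=P(T\le t)\ge R/r$. Then $r\ge R\ge(\log n)^2$. Mark all random edges, of which there are at most $18r^2$. A geodesic from $0$ to $y$ ends with a segment of at least $r$ edges in $Q(y,r)$. By {\bf (R1)}, Lemma \ref{TILT} applies with $h=\lceil c_1r\rceil$, with $s=2w\ge4\delta$, and with an event $D$ of probability at least $p-r^{-2}\ge p/2$. It gives $P(T\le t-s_0)\ge cp^2\ge R^{-3}p^2$.

Now assume {\bf H}$(\rho_k,s_k)$, and let $s_{k+1}\le\sqrt R$. We prove {\bf H}$(\rho_{k+1},s_{k+1})$ by a second induction, on the radius $r$. For $r<\rho_{k+1}$ there is nothing to prove. Consider a local problem of radius $r\ge\rho_{k+1}=R^{19}\rho_k$ with $p=P(T\le t)\ge\rho_{k+1}/r$.

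If $t$ is balanced, apply Lemma \ref{DICH} with $S=R$. In case (i) we have $P(T\le t-s_{k+1})\ge c_2p^2$. In case (ii), Lemma \ref{TRIALS} gives $P(T\le t-s_{k+1})\ge\kappa p/(4R^2)$. Both bounds are at least $R^{-3}p^2$.

If $t$ is not balanced, then
$$ E[M;\,M>2p]=P(T\le t,\,M>2p)>p/2 . $$
Fixing the outer weights produces a local problem of radius $r/2$, in which $\{T\le t\}$ has probability $M$. When $M>2p$ we have $M\ge\rho_{k+1}/(r/2)$. The second induction hypothesis therefore gives
$$ P(T\le t-s_{k+1})\ge R^{-3}E[M^2;\,M>2p]\ge R^{-3}\cdot2p\cdot\frac p2=R^{-3}p^2 . $$
This completes both inductions. The size of $n$ required in these steps does not depend on $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{KEY}]
Let $k$ be the largest integer with $s_k\le\sqrt R$. Then $2s_k-w>\sqrt R$ and $k\le\frac12\log_2R+C$. Since $19/(2\log2)<14$, for large $n$ we have
$$ \log(R^{19}\rho_k)=(19k+20)\log R\le14(\log R)^2=\tfrac78\log n . $$
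In particular $\rho_k\le n^{7/8}$ and $s_k\ge\frac12\sqrt R$, so (a) follows from Lemma \ref{IND}.

In (b), the radius is at least $R^{19}\rho_k$, and $t$ is balanced because $p\ge1/2$. Apply Lemma \ref{DICH}. Its case (i) gives $P(T\le t-\sqrt S)\ge c_2/4$. In its case (ii), Lemma \ref{TRIALS} with $(\rho,s)=(\rho_k,s_k)$ gives $P(T\le t-\sqrt R)\ge\kappa/(8S^2)$.
\end{proof}

\end{document}
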